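# Weighted Parsing of Cyclic Inputs in Truly Subcubic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the best derivation problem for a weighted context-free grammar and an arbitrary weighted automaton with $n$ states. If the automaton has cycles, the published algorithms take essentially cubic time. We give a randomized algorithm which, for positive integer costs, computes all values exactly in time $O(n^{3-\varepsilon}b^{O(1)})$. Here $\varepsilon>0$ is an absolute constant and $b$ is the bit length of the numbers in the input and output. The method also lowers the exponent $3f$ for binary linear context-free rewriting systems of fan-out $f$.

## 1 Introduction

A weighted parser receives a grammar with weighted rules and an input, and it combines the weights of all analyses of that input. Goodman [Goo99] describes this task for semirings, and Mörbitz and Vogler [MV19] describe it for multioperator monoids. A central instance is the search for a best derivation. There the weights are costs, typically negative logarithms of probabilities in fixed-point notation.

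The input need not be a single sentence. A speech recognizer supplies a lattice of candidates, while error models, infix constraints, and $n$-gram models supply automata with cycles. One then parses the intersection of the grammar and the automaton [BPS61]. The same computation finds shortest paths under context-free constraints [BJM00] and cheapest executions of recursive programs [RSJM05].

We fix a context-free grammar $G$ and consider the following *automaton parsing problem* (cf. Section 3).

**Given:**

1. a cost in $\mathbb N$ for each rule of $G$, and
2. an automaton with $n$ states and transition costs in $\mathbb N$.

**Compute:** for every nonterminal $A$ and all states $p,q$,
$$\operatorname{parse}(A,p,q)=\min_d\big(\operatorname{cost}(d)+\mu_{\operatorname{yield}(d)}(p,q)\big),$$
where $d$ ranges over the derivation trees of $A$, and $\mu_w(p,q)$ is the least cost of reading $w$ from $p$ to $q$.

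The associated deduction system has $\Theta(n^2)$ items and $\Theta(n^3)$ inferences. The literature offers the following ways of evaluating it.

- Nederhof [Ned03] uses Knuth's generalization of Dijkstra's algorithm [Knu77]. This permits cycles and examines every inference once.
- The value computation algorithm of [MV19] permits many more weight algebras. It sweeps over all inferences repeatedly, so it is not faster.
- For a string or an acyclic lattice, Valiant's method [Val75] reduces the problem to min-plus matrix products [Aku99]. These have recently become truly subcubic through the work of Alman and Vassilevska Williams [AV26]. The method needs an evaluation order that is known in advance, and cycles destroy that order.
- With cycles, even the unweighted problem is known as a *cubic bottleneck* [HM97]. Its published improvements are polylogarithmic ([Ryt85, Cha08]; see also [BM26]).

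We show that weighted parsing of cyclic inputs does not require cubic time. Our algorithm combines three reductions.

First, Newton's method replaces the deduction system by a short sequence of distance problems. The graphs in these problems have $\Theta(n^2)$ vertices and $\Theta(n^3)$ implicitly given edges.

Second, shortcuts and potentials replace each distance problem by searches of depth $n^{1-\Omega(1)}$. This is slightly less than the square root of the number of vertices.

Third, we run such searches without examining most edges. Each search consults tables that count its unvisited successors, and it corrects outdated counts by hand. About $n$ tables must be recomputed during a search. Since the depth is polynomially smaller than $n$, they can be recomputed in large batches, where matrix algorithms apply.

We prove the following results.

- If all rule costs or all transition costs are positive, then the automaton parsing problem can be solved in time $O(n^{3-\varepsilon}b^{O(1)})$ (Theorem 6.1).
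- If zero costs are permitted, then one further factor $\log\ell$ suffices to obtain every value that is attained by a word of length at most $\ell$ (Theorem 6.2).
- Binary linear context-free rewriting systems of fan-out $f$ with positive rule costs can be parsed in time $O(n^{3f-\varepsilon_f}b^{O(1)})$, where $\varepsilon_f>0$ (Theorem 6.3).

All three follow from a theorem on deduction systems (Theorem 5.2), which rests on a theorem on distances in implicit graphs (Theorem 4.5). Section 6.3 states their limits.

Several ingredients are due to others. The first reduction is that of Esparza, Kiefer, and Luttenberger [EKL10]. Our shortcuts follow the recursion and the elimination argument of Jambulapati, Liu, and Sidford [JLS19], who build on [Fin18]. The weighted form of that recursion appears in [CFR20], and [ABPS26] cut it short to pass below square-root depth. The step from approximate to exact distances follows the ideas of [RHM+23, CF23] and Gabow's scaling [Gab85]. These graph algorithms read every edge, so we cannot call them, and we prove the variants that we need. Our new tool is the search procedure of Lemma 4.1. The more technical proofs are in Appendix A.

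## 2 Preliminaries

### 2.1 Basic notions

We write $\mathbb N=\{0,1,\dots\}$ and $[n]=\{1,\dots,n\}$. Logarithms have base 2. Algorithms run on a randomized word RAM with words of $O(\log n)$ bits. An event holds *with high probability* (whp) if its probability is at least $1-n^{-a}$, for a constant $a$ that can be chosen arbitrarily large. A run that exceeds its time bound is aborted.

> *Throughout, $n$ is sufficiently large, and all input numbers have at most $b$ bits. The notation $O^*(\cdot)$ hides factors $n^{o(1)}b^{O(1)}$. We assume $b\le n$, since otherwise the cubic algorithms already meet our bounds.*

### 2.2 Counting triangles

We use two published algorithms, together with the bound $\omega<2.38$ on the exponent of matrix multiplication [CW90].

**Theorem 2.1** ([AV26, Theorem 2]). For a tripartite graph with $h$ vertices and integer edge weights of absolute value $h^{O(1)}$, one can decide in time $O(h^{2.9983})$ whether some triangle has total weight zero.

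**Theorem 2.2** ([Mat91]; see [CVX23] for this form). For $h\times h$ integer matrices $X,Y$, the numbers $|\{k: X_{ik}=Y_{kj}\}|$ for all $i,j$ can be computed with $h^{(3+\omega)/2+o(1)}$ operations.

The next lemma follows from these theorems by the method of [CVX23].

**Lemma 2.3.** There is a constant $\gamma\in(0,1)$ with the following property. Let $X,Y,Z$ be $h\times h$ matrices, $h\le n$, whose entries are undefined or integers with $O(b+\log n)$ bits. In time $O^*(h^{3-\gamma})$ one can compute whp, for all $i,j$, the number of $k$ such that $X_{ik},Y_{kj},Z_{ij}$ are defined and $X_{ik}+Y_{kj}\le Z_{ij}$.

*Proof.* See Appendix A.1. ∎

## 3 Weighted deduction systems and the automaton parsing problem

### 3.1 Weighted deduction systems

A *deduction system* consists of a finite set of *items* and a set of *inferences*. An inference has a conclusion, at most two premises, and a cost in $\mathbb N$. It is an *axiom* if it has no premises. A *derivation* of an item is a finite tree of inferences, and its cost is the sum of their costs. We write $\operatorname{val}(I)$ for the least cost of a derivation of $I$, or $\infty$ if there is none.

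Fix $\delta\in(0,1]$. A *$\delta$-system of order $n$* has $O(n^2)$ items. Its inferences are given by

- a list of $O(n^{3-\delta})$ *explicit inferences*, and
- $O(1)$ *product rules*. Each consists of a cost $c$ and three injective maps $A,B,C$ from $[n]^2$ to the items. It represents the $n^3$ inferences $A(p,q)\leftarrow B(p,r),\,C(r,q)$ of cost $c$.

The *Strahler number* of a leaf is 0. A unary node inherits the number of its child. A binary node whose children have numbers $\sigma_1,\sigma_2$ has number $\max(\sigma_1,\sigma_2)$ if these differ, and $\sigma_1+1$ otherwise. Thus its number is at most $\max(\sigma_1,\sigma_2+1)$, in either order of the children. A derivation with Strahler number $j$ has at least $2^j$ leaves.

### 3.2 Grammars and automata

A *weighted automaton* with state set $[n]$ has a matrix $\mu_a\in(\mathbb N\cup\{\infty\})^{n\times n}$ for each terminal $a$. For a word $w$, the matrix $\mu_w$ is the min-plus product of the matrices of its letters. For the empty word it is the min-plus identity. Initial and final costs can be added to the result in time $O(n^2)$, so we omit them.

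We bring the fixed grammar $G$ into binary form. Each terminal $a$ in a right-hand side is replaced by a new nonterminal $T_a$. Long right-hand sides are split using new nonterminals and rules of cost 0. Let $\mathcal N$ be the resulting set of nonterminals.

The items are the triples $(A,p,q)\in\mathcal N\times[n]^2$, and the inferences are as follows.

- If $\mu_a(p,q)$ is finite, then $(T_a,p,q)$ is an axiom of that cost.
- A rule of $A$ with empty right-hand side gives the axioms $(A,p,p)$.
- A rule $A\to B$ gives the inferences $(A,p,q)\leftarrow(B,p,q)$.
- A rule $A\to BC$ gives a product rule.

In the last three cases the inferences carry the cost of the rule. This is a 1-system of order $n$. By the usual intersection construction, $\operatorname{val}(A,p,q)=\operatorname{parse}(A,p,q)$ for each original nonterminal $A$. The *yield* of a derivation is the word spelled by its axioms of the first kind.

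**Lemma 3.1.** Let $\ell\ge1$. If an item has a cheapest derivation whose yield has length at most $\ell$, then it has a cheapest derivation with Strahler number at most $|\mathcal N|+\log\ell$.

*Proof.* See Appendix A.2. ∎

## 4 Distance computation algorithm

### 4.1 Lined graphs

A *lined graph* is a directed multigraph with $N=\Theta(n^2)$ vertices and edge costs $c(e)\in\mathbb N$. It is given by

- a list of *explicit edges* with their costs,
- $O(1)$ matrices in $(\mathbb N\cup\{\infty\})^{n\times n}$ and an integer *potential* $\varphi$ on the vertices, and
- $O(n)$ *lines*, such that each vertex occurs in $O(1)$ of them.

A line consists of distinct *tails* $u_1,\dots,u_n$, distinct *heads* $v_1,\dots,v_n$, and one of the matrices, say $M$. For each finite $M_{ij}$ it represents an edge $u_i\to v_j$ of cost $M_{ij}+\varphi(u_i)-\varphi(v_j)$. We write $d(u,v)$ for the distance from $u$ to $v$. The reverse of a lined graph is again a lined graph.

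Given a *unit* $\theta>0$, the *delay* $\tau(e)$ of an edge is the least number in $\{1,2,4,\dots\}$ that is at least $c(e)/\theta$. Hence
$$c(e)\le\theta\,\tau(e)\le 2c(e)+\theta. \tag{1}$$
All units below are rationals with $O(\log n)$ bits. For a vertex set $X$, we write $\tau_X(u,v)$ for the least delay of a path from $u$ to $v$ inside $X$.

### 4.2 Bounded searches

A *search task* consists of a unit, an integer *horizon* $\Lambda\in[n]$, a family of disjoint vertex sets called *parts*, and a family of *searches*. A search has a part $X$ and one or more start vertices $u\in X$, each with an integer start time $t_u\in[0,\Lambda]$. It *reaches* $v\in X$ at time $\min_u(t_u+\tau_X(u,v))$, provided that this time is at most $\Lambda$.

Solving the task means listing, for each search, the reached vertices and their times. The *load* is the maximum number of searches that reach one vertex.

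**Lemma 4.1.** A search task with horizon $\Lambda$ and load $K$, in a lined graph with $m$ explicit edges, can be solved whp in time
$$O^*\Big(K\big(n^3(\Lambda/n)^{\gamma/4}+m\big)\Big).$$

*Proof.* Let $h=\lceil\sqrt{n/\Lambda}\rceil$ and $g=\lceil h^{\gamma/2}\rceil$. Divide $[n]$ into *cells* of at most $h$ consecutive positions, using $\lceil n/h\rceil$ cells. Group the cells into $O(g)$ *blocks* of $O(n/g)$ positions each. This is possible because $gh=O(n)$.

*Tables.* Consider a line and a set $Y\subseteq[n]$ of head positions. Its *table* has an entry for each tail position $i$, each block $B$, and each $q\le\log\Lambda$. The entry is the number of $j\in Y\cap B$ such that the line has an edge $u_i\to v_j$ of delay at most $2^q$. The condition on this edge is
$$-\varphi(v_j)+M_{ij}\le\lfloor 2^q\theta\rfloor-\varphi(u_i).$$

Suppose that up to $h$ tables are requested for lines with the same matrix $M$. For each $q$ and each pair of cells we apply Lemma 2.3 once. Its row index is the request, its inner index is $j$, and its column index is $i$. Entries with $j\notin Y$ or $M_{ij}=\infty$ are undefined. This takes time $O^*(n^2h^{1-\gamma})$ altogether. Hence any batch of $z$ tables takes time
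$$O^*\big((z/h+1)\,n^2h^{1-\gamma}\big). \tag{2}$$

Call a part *large* for a line if it contains more than $n/g$ of its heads. Initially we compute, for each line and each part large for it, the table of all heads in that part. These are $O(ng)$ tables.

For each search and each line for which its part is large, we keep a table, belonging to some set $Y$, and a list $P\subseteq Y$. The invariant is that $Y\setminus P$ consists of the positions of those heads in the part which the search has not reached. Such a *record* is created when first needed, with a pointer to the initial table and an empty list. When the search reaches a head, its position is appended to $P$.

A record is *stale* if $|P|>n/g$. To *refresh* it, we compute the table of $Y\setminus P$ and empty the list. Each record is refreshed at most $g$ times.

*Events.* We simulate the times $t=0,\dots,\Lambda$ for all searches together. Start vertices are reached at their start times unless they were reached earlier. When a search first reaches $u$, at time $t$, it creates the following events, omitting those due after $\Lambda$.

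- For each explicit edge $e\colon u\to v$ inside the part: reach $v$ at time $t+\tau(e)$.
- For each line with tail $u$ and each $q$: at time $t+2^q$, reach all unreached heads in the part to which the line has an edge from $u$ of delay at most $2^q$.

Every edge thus takes effect after exactly its delay, so the computed times are correct. Since delays are positive, all events due at time $t$ exist before that time is processed.

An event of the second kind is handled as follows. If the part is not large for the line, we scan its at most $n/g$ heads. If the part is large and the record is not stale, we read the table entries for $u$ and $q$ and subtract the contribution of $P$. This takes time $O^*(g+n/g)=O^*(n/g)$ and gives the exact number of wanted heads in each block. We then scan the blocks with a positive number. Each scan takes time $O^*(n/g)$ and reaches at least one new vertex.

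If the record is stale, we postpone the event. Once only postponed events remain at time $t$, we refresh all stale records in one batch and resume. An event still waiting at the $z$-th batch of this time step has had its record refreshed in each of these batches. Therefore a time step has at most $g$ batches.

*Running time.* There are $O(Kn^2)$ pairs of a search and a reached vertex. So all events together take time $O^*(Kn^3/g+Km)$. The lists receive $O(Kn^2)$ entries, and each refresh consumes more than $n/g$ of them. Thus $O(Kng)$ tables are computed, in $O(\Lambda g)$ batches. By (2), they take time
$$O^*\big(Kn^3gh^{-\gamma}+\Lambda g\,n^2h^{1-\gamma}\big).$$
Since $g=\Theta(h^{\gamma/2})$ and $\Lambda h=O(n)$, the total is $O^*(Kn^3h^{-\gamma/2}+Km)$. ∎

### 4.3 Shortcuts

Lemma 4.1 saves a polynomial factor when the horizon is $n^{1-\Omega(1)}$. We now reduce general distance problems to this case.

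> *In the rest of Section 4 and in Appendices A.3–A.5, we fix $\delta\in(0,1]$ and put*
> $$\eta=\min(\gamma/32,\ \delta/8),\qquad \varepsilon_0=\gamma\eta/16,\qquad k=2^{\lceil\sqrt{\log n}\rceil},\qquad D=k^{\lfloor(1-\eta/2)\log_k n\rfloor}.$$

Thus $k=n^{o(1)}$, and $D=n^{1-\eta/2+o(1)}$ is a power of two. A *shortcut* is an additional edge $u\to v$ whose delay is that of some path from $u$ to $v$.

**Lemma 4.2.** Let a lined graph with $m$ explicit edges and a unit be given. In time $O^*(n^{3-\varepsilon_0}+n^{2\eta}m)$ one can compute a random set of at most $n^{2+2\eta+o(1)}$ shortcuts with the following property. For each fixed path of delay at most $D$, with probability at least $1/2$, the extended graph has a path with the same endpoints, at most $n^{1-\eta+o(1)}$ edges, and delay at most $n^{o(1)}D$.

*Proof.* See Appendix A.3. ∎

Repeating this construction shortens all relevant paths, with a subpolynomial increase in cost.

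**Lemma 4.3.** For a lined graph with $O(n^{3-\delta})$ explicit edges, one can compute whp, in time $O^*(n^{3-\varepsilon_0})$, a set $H$ of at most $n^{2+2\eta+o(1)}$ additional explicit edges such that

1. adding $H$ changes no distance, and
2. if $d(u,v)\le 2N$, then the extended graph has a path from $u$ to $v$ with at most $D$ edges and cost at most $\alpha\,d(u,v)$.

Here $\alpha=n^{o(1)}$ is a positive integer that does not depend on the graph.

*Proof.* See Appendix A.4. ∎

### 4.4 Exact distances

The next lemma provides distance estimates that respect every edge up to a fixed factor.

**Lemma 4.4.** Let a lined graph have $O(n^{3-\delta})$ explicit edges and a vertex $s$ with $d(s,v)\le N$ for all $v$. In time $O^*(n^{3-\varepsilon_0})$ one can compute whp an integer-valued function $\psi$ with
$$\psi(s)=0,\qquad \psi(v)\ge d(s,v),\qquad \psi(v)\le\psi(u)+C\,c(e)$$
for all vertices $v$ and all edges $e\colon u\to v$. Here $C=n^{o(1)}$ is a positive integer that does not depend on the graph.

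*Proof.* See Appendix A.5. ∎

**Theorem 4.5.** Let a lined graph have potential 0 and $O(n^{3-\delta})$ explicit edges. Given a vertex $s$ and $W\in\mathbb N$, one can compute $\min(d(s,v),W+1)$ for all $v$, whp, in time $O^*(n^{3-\varepsilon_0})$.

*Proof.* Delete all edges of cost greater than $W$, and add an edge of cost $W+1$ from $s$ to every other vertex. The distances from $s$ are now the required numbers.

Let $c_i=\lfloor c/2^i\rfloor$, and let $d_i$ denote the distances from $s$ under $c_i$. Rounding the matrices and explicit costs shows that each $c_i$ defines a lined graph. We have $d_i=0$ for $i=\lceil\log(W+2)\rceil$. It remains to obtain $d_i$ from $d_{i+1}$.

Put $\varphi=2d_{i+1}$ and give each edge $e\colon u\to v$ the cost
$$c_\varphi(e)=c_i(e)+\varphi(u)-\varphi(v).$$
These costs are nonnegative because $2c_{i+1}\le c_i$. The distance of $v$ from $s$ under $c_\varphi$ is $r(v)=d_i(v)-\varphi(v)$. It is at most $N$ because $c_i\le 2c_{i+1}+1$.

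Apply Lemma 4.4 to $c_\varphi$ and add $\lceil\psi/C\rceil$ to $\varphi$. Since $c_\varphi(e)$ is an integer,
$$\lceil\psi(v)/C\rceil\le\lceil\psi(u)/C\rceil+c_\varphi(e).$$
So all costs remain nonnegative, and $\varphi(s)$ remains 0. The new distance of $v$ is
$$r(v)-\lceil\psi(v)/C\rceil\le(1-1/C)\,r(v).$$
After $O(C\log N)$ repetitions these nonnegative integers are all zero, which means $\varphi=d_i$. In total we call Lemma 4.4 $O^*(1)$ times. ∎

## 5 Correctness and complexity of the parsing algorithm

The parsing algorithm receives a $\delta$-system and numbers $W$ and $j$. It starts with $\nu_{-1}(I)=\infty$ for all items $I$. For $i=0,\dots,j$ it forms a graph $\Gamma_i$ on the items and a new vertex $s$, with the following edges:

- $s\to I$ of cost $c$, for each axiom $I$ of cost $c$;
- $I_1\to I$ of cost $c$, for each inference $I\leftarrow I_1$ of cost $c$;
- $I_1\to I$ of cost $c+\nu_{i-1}(I_2)$ and $I_2\to I$ of cost $c+\nu_{i-1}(I_1)$, for each inference $I\leftarrow I_1,I_2$ of cost $c$.

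Edges of infinite cost are omitted. The algorithm sets $\nu_i(I)$ to the distance from $s$ to $I$ if this is at most $W$, and to $\infty$ otherwise. Its output is $\nu_j$.

**Lemma 5.1.** Every finite $\nu_i(I)$ is the cost of a derivation of $I$. Moreover, $\nu_i(I)\le\operatorname{cost}(d)$ for each derivation $d$ of $I$ with cost at most $W$ and Strahler number at most $i$.

*Proof.* We use induction on $i$. A path from $s$ to $I$ describes one branch of a derivation. Attaching derivations for the finite values $\nu_{i-1}$ along this branch proves the first claim.

For the second claim, descend from the root of $d$, always choosing a child with the largest Strahler number. Every sibling passed has Strahler number at most $i-1$ and cost at most $W$. For $i=0$ there are no such siblings. By induction, this branch gives a path in $\Gamma_i$ of cost at most $\operatorname{cost}(d)$. ∎

**Theorem 5.2.** For every $\delta\in(0,1]$ there is an $\varepsilon>0$ with the following property. Given a $\delta$-system of order $n$ and numbers $W,j$, one can compute upper bounds on all values in time $O((j+1)\,n^{3-\varepsilon}b^{O(1)})$. Whp the bound equals $\operatorname{val}(I)$ whenever $\operatorname{val}(I)\le W$ and $I$ has a cheapest derivation with Strahler number at most $j$.

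*Proof.* If $j>n$, Knuth's algorithm meets the time bound. Otherwise we run the parsing algorithm, whose correctness is Lemma 5.1.

Each $\Gamma_i$ is a lined graph with potential 0, after padding with isolated vertices if necessary. Explicit inferences give $O(n^{3-\delta})$ explicit edges. A product rule $(A,B,C,c)$ gives two families of lines.

- For each $p$, there is a line with tails $B(p,\cdot)$, heads $A(p,\cdot)$, and matrix $M_{rq}=c+\nu_{i-1}(C(r,q))$.
- For each $q$, there is a line with tails $C(\cdot,q)$, heads $A(\cdot,q)$, and matrix $M'_{rp}=c+\nu_{i-1}(B(p,r))$.

Each family shares one matrix. By injectivity, each item occurs in $O(1)$ lines. Theorem 4.5 now gives the claim for any $\varepsilon<\varepsilon_0$. ∎

Call a class of systems *shallow* if each derivable item $I$ has a cheapest derivation with Strahler number $O(\log(\operatorname{val}(I)+2))$, with one constant for the whole class.

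**Corollary 5.3.** For a shallow class of $\delta$-systems, all values can be computed whp in time $O(n^{3-\varepsilon}b^{O(1)})$. Here $b$ bounds the bit lengths of the costs and of the finite values, and it need not be known in advance.

*Proof.* Run the algorithm with $W=2^\beta$ and a sufficiently large $j=O(\beta)$, for $\beta=1,2,4,\dots$. Each run finds exactly the items of value at most $W$, with their values. Stop when this set of items is closed under all inferences. We test closure by scanning the explicit inferences and computing one Boolean matrix product per product rule. A closed set contains all derivable items, and the test succeeds once $\beta\ge b$. ∎

## 6 Application scenarios

### 6.1 Context-free grammars

**Theorem 6.1.** There is an absolute constant $\varepsilon>0$ such that the following holds for every context-free grammar. If all rule costs are positive, or all transition costs are positive, then the automaton parsing problem can be solved whp in time
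$$O(n^{3-\varepsilon}b^{O(1)}),$$
where $b$ is the maximum bit length of a finite number in the input or output.

*Proof.* We use the 1-system of Section 3.2. Consider a derivation of cost $v$. If all transition costs are positive, its yield has length at most $v$. If all original rule costs are positive, it uses at most $v$ original rules, so its yield has length $O(v+1)$. By Lemma 3.1, the systems form a shallow class.

A finite value of an auxiliary item is a sum of $O(1)$ input costs and values of original items. So it has $b+O(1)$ bits, and Corollary 5.3 applies. ∎

In particular, the running time is truly subcubic whenever the costs and values are polynomially bounded. The automaton may be dense and may have arbitrary cycles.

**Theorem 6.2.** Let arbitrary costs in $\mathbb N$ and numbers $W$ and $\ell\ge2$ be given. In time $O(n^{3-\varepsilon}b^{O(1)}\log\ell)$ one can compute upper bounds on all values $\operatorname{parse}(A,p,q)$. Whp the bound is exact for each value that is at most $W$ and is attained by a word of length at most $\ell$. Here $b$ bounds the bit lengths of the costs and of $W$.

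*Proof.* Apply Theorem 5.2 with $j=|\mathcal N|+\lceil\log\ell\rceil$, and use Lemma 3.1. ∎

### 6.2 Linear context-free rewriting systems

In a *linear context-free rewriting system* (LCFRS) of fan-out $f$, each nonterminal generates tuples of words of a fixed arity at most $f$. A rule builds its tuple by concatenating terminals and the components of its premises, using each component exactly once (cf. [MV19, Section 4.1.2]). The system is *binary* if each rule has at most two premises.

For a nonterminal $A$ of arity $e$, the automaton parsing problem asks for the values
$$\min_d\Big(\operatorname{cost}(d)+\sum_{i=1}^{e}\mu_{w_i}(p_i,q_i)\Big)$$
for all states $p_1,q_1,\dots,p_e,q_e$. Here $d$ ranges over the derivation trees of $A$, and $(w_1,\dots,w_e)$ is the tuple generated by $d$. The standard deduction system has $O(n^{3f})$ inferences.

**Theorem 6.3.** For every $f\ge2$ there is an $\varepsilon_f>0$ such that the following holds for every binary LCFRS of fan-out $f$. If all rule costs are positive, then the automaton parsing problem can be solved whp in time $O(n^{3f-\varepsilon_f}b^{O(1)})$, with $b$ as in Theorem 6.1.

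*Proof.* See Appendix A.6. ∎

### 6.3 Scope of the results

The grammar $S\to SS\mid a$ expresses all-pairs shortest paths. Hence Theorem 6.1 cannot be proved without a truly subcubic algorithm for that problem, such as the one in [AV26]. Our algorithm uses integer arithmetic, and it does not extend to arbitrary weight algebras. We have not optimized the exponent. The proofs give $\varepsilon=10^{-12}$ in Theorem 6.1, so the improvement is asymptotic only.

With all costs zero, Theorem 6.2 solves unweighted context-free reachability in truly subcubic time for witnesses of length up to $2^{n^{\varepsilon/2}}$. This is incompatible with the NFA acceptance hypothesis, from which [BGKL24] derive a cubic lower bound. Indeed, acceptance of a word of length $n$ by an $n$-state automaton is an instance with witnesses of length $2n+1$. It uses the rules $S\to\bar aSa\mid\#$ and a path that spells the reversed word in barred letters and then enters the automaton on $\#$.

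Shortest witnesses can, however, be exponentially long [Pie92]. On such instances $\log\ell$, or the bit length $b$ of the output, can be so large that our bounds give no improvement. We therefore do not settle the unweighted problem in full generality.

## A Additional proofs

### A.1 Counting triangles (Lemma 2.3)

*From inequalities to equations.* After adding suitable constants, all entries lie in $[0,2^B)$ with $B=O(b+\log n)$. An ordinary matrix product counts the $k$ for which the entries are defined. So it suffices to count those with $x+y>z$, where $(x,y,z)=(X_{ik},Y_{kj},Z_{ij})$.

Put $E_l=\lfloor z/2^l\rfloor-\lfloor x/2^l\rfloor-\lfloor y/2^l\rfloor$. Then $E_B=0$ and
$$E_l=2E_{l+1}+z_l-x_l-y_l,$$
where $x_l,y_l,z_l$ are the bits at position $l$. Hence $E_{l+1}\ge2$ implies $E_l\ge2$, and $E_{l+1}<0$ implies $E_l<0$. Thus $x+y>z$ if and only if there is an $l$ with $E_{l+1}\in\{0,1\}$ and $E_l<0$. This $l$ is unique.

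We enumerate $l$, the value of $E_{l+1}$, and the three bits. Prescribed bits are enforced by making the other entries undefined. This leaves $O(B)$ instances in which we count, for all $i,j$, the *witnesses* $k$ with $X_{ik}+Y_{kj}=Z_{ij}$.

*Reducing the numbers.* If $B\ge h$ or $h$ is bounded, brute force takes time $O^*(h^2)$. Otherwise reduce all entries modulo a random prime in $[h^6,2h^6]$. Only $O(h^3B)=O(h^4)$ primes divide one of the nonzero numbers $x+y-z$. So, with probability at least $1/2$, no false witness arises. True witnesses are never lost, and the minimum count over $O(\log n)$ trials is correct whp. A congruence between residues amounts to two equations, so we may assume entries of size $O(h^6)$.

*Pairs with few witnesses.* Divide $[h]^3$ into cubes of side $s=\lceil h^{1/30}\rceil$. In each cube, repeatedly find a triple $(i,k,j)$ with $k$ a witness for $(i,j)$. Each attempt needs $O(\log s)$ calls of Theorem 2.1, by halving the index sets. Undefined or deleted entries are represented by large weights.

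After a success, list all witnesses of $(i,j)$ in this cube and delete the pair from the cube. Once a pair has at least $h^{0.9}$ listed witnesses, call it *heavy* and delete it from all cubes. There are $O(h^{2.9})$ successful attempts and $O(h^{2.9})$ unsuccessful ones. They take time $O^*(h^{2.9+2.9983/30})$ and determine the counts of all pairs that are not heavy.

*Heavy pairs.* The greedy algorithm finds, in time $O^*(h^{2.9})$, a set of $O(h^{0.1}\log h)$ indices that contains a listed witness of every heavy pair. If $k_0$ is a witness for $(i,j)$, then $k$ is a witness exactly if
$$X_{ik}-X_{ik_0}=Y_{k_0j}-Y_{kj}.$$
One application of Theorem 2.2 per chosen $k_0$ counts these $k$. Undefined entries receive values that match nothing. This takes time $O^*(h^{2.79})$. Hence $\gamma=1/20000$ suffices. ∎

### A.2 Strahler numbers (Lemma 3.1)

In a subderivation with empty yield, all items have the form $(B,r,r)$ for one state $r$. Removing the portion between two equal items on a branch does not increase the cost. So we may assume that each such subderivation has height, and therefore Strahler number, less than $|\mathcal N|$.

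We show by induction that a subderivation with yield length $t\ge1$ has Strahler number at most $|\mathcal N|+\log t$. Only binary nodes need an argument. Let the second child be one with the shorter yield. That yield is empty or has length at most $t/2$. In both cases its Strahler number $\sigma_2$ satisfies $\sigma_2+1\le|\mathcal N|+\log t$. The first child satisfies $\sigma_1\le|\mathcal N|+\log t$ by induction. The node has number at most $\max(\sigma_1,\sigma_2+1)$, which proves the claim. ∎

### A.3 Construction of shortcuts (Lemma 4.2)

Let $A$ be a large constant, and put
$$L=\lfloor(1-\eta)\log_k n\rfloor,\qquad \rho_r=Dk^{2-r},\qquad z_r=N/k^{2r},\qquad p_r=\frac{A\log n}{z_{r+1}}.$$
The radii $\rho_0,\dots,\rho_L$ are integers, and $p_r<1$ for $r<L$. Moreover,
$$k^L=n^{1-\eta+o(1)},\qquad z_L=n^{2\eta+o(1)},\qquad \rho_L=n^{\eta/2+o(1)},\qquad (\log n)^{O(L)}=n^{o(1)}.$$

**The procedure.** At level 0 there is one part, containing all vertices. At each level $r<L$ we perform the following steps.

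1. Choose $R$ uniformly from $\{\rho_r,\dots,2\rho_r-1\}$. Independently, make each vertex of each part a *pivot* with probability $p_r$.
2. Search from every pivot within its part, with horizon $3\rho_r$, in the graph and in its reverse. Record a shortcut for every distance found.
3. Give each vertex $v$ of a part $X$ a *label* consisting of two sets. The first contains the pivots $w\in X$ with $\tau_X(w,v)\le R$. The second contains those with $\tau_X(v,w)\le R$.
4. Discard $v$ if these two sets intersect. Split the remaining vertices of each part by their labels, obtaining the parts of level $r+1$.

At level $L$, search from every remaining vertex within its part, with horizon $\rho_L$, and record the shortcuts. None of these searches uses the recorded shortcuts.

For a path $Q$ in a part $X$ of level $r$, let $\operatorname{Near}_r(Q)$ be the set of $u\in X$ such that $\tau_X(u,v)\le3\rho_r$ or $\tau_X(v,u)\le3\rho_r$ for some $v\in Q$. A pivot $w\in X$ is a *bridge* for $Q$ if $\tau_X(v,w)\le R$ and $\tau_X(w,v')\le R$ for some $v,v'\in Q$. If $Q$ has no bridge, none of its vertices is discarded.

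**Lemma A.1.** Let $r<L$, and let $Q$ be a path of delay at most $\rho_r/2$ in a part $X$, fixed before the pivots of level $r$ are chosen. Whp, $Q$ has a bridge or
$$\Big|\bigcup_{v\in Q}\operatorname{Near}_{r+1}(v)\Big|\le z_{r+1}.$$

*Proof.* Fix $R$. Let $U$ be the set of $u\in X$ with $\tau_X(u,v)\le3\rho_{r+1}$ for some $v\in Q$, and let $f(u)$ be the first such $v$ on $Q$. For distinct $u,w\in U$, say that $w$ *eliminates* $u$ if

- $\tau_X(u,w)\le R$, or
- $f(w)$ is not later than $f(u)$, and $\tau_X(w,u)>R$.

Suppose that $Q$ has no bridge and a pivot $w$ eliminates $u$. We claim that $u$ differs in label from every $v\in Q$ with $\tau_X(u,v)\le3\rho_{r+1}$. In the first case $\tau_X(v,w)>R$, since otherwise $w$ would be a bridge. In the second case $v$ is not earlier than $f(w)$, so
$$\tau_X(w,v)\le3\rho_{r+1}+\rho_r/2\le R<\tau_X(w,u).$$
This proves the claim.

Of any two vertices in $U$, at least one eliminates the other. Indeed, name them so that $f(w)$ is not later than $f(u)$. If $\tau_X(w,u)>R$, then $w$ eliminates $u$, and otherwise $u$ eliminates $w$.

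Put $y=z_{r+1}/5$. If $t$ vertices each have fewer than $y$ eliminators, then $t(t-1)/2\le ty$, so $t\le2y+1$. Every other vertex of $U$ is eliminated by a pivot, except with probability $(1-p_r)^y\le n^{-A/5}$.

Restricting to a smaller part cannot decrease distances. So whp, unless there is a bridge, at most $2y+1$ vertices can reach some $v\in Q$ with delay at most $3\rho_{r+1}$ inside the new part of $v$. The same argument applies to the reverse graph, and $2(2y+1)\le z_{r+1}$. ∎

**Running time.** A single vertex has a bridge exactly if it is discarded. Applying Lemma A.1 to single vertices gives, whp,
$$|\operatorname{Near}_r(v)|\le z_r\quad\text{for every vertex }v\text{ remaining at level }r. \tag{3}$$
For $r=0$ this is trivial. By Chernoff's bound, each of these sets contains $O(p_rz_r)=O(k^2\log n)$ pivots whp.

At levels $r<L$ the load is therefore $n^{o(1)}$, and the horizon is at most $n^{1-\eta/2+o(1)}$. By Lemma 4.1, these levels take time $O^*(n^{3-\gamma\eta/8}+m)$. At level $L$ the load is at most $z_L$ and the horizon is at most $\sqrt n$. This level takes time $O^*(n^{3+2\eta-\gamma/8}+n^{2\eta}m)$.

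Since $\eta\le\gamma/32$, both bounds are as claimed. The loads also show that there are at most $n^{2+2\eta+o(1)}$ shortcuts.

**Replacing a path.** Fix a path $P$ of delay at most $D$. We may assume that it is simple. For the analysis we maintain disjoint subpaths of $P$, called *pieces*. A piece of level $r$ lies in one part and has delay at most $\rho_r/2$. At level 0, the only piece is $P$.

At level $r<L$ we treat the pieces as follows.

1. A *violation* consists of a pivot $w$ and an edge $u\to v$ of a piece such that $\tau_X(w,u)\le R<\tau_X(w,v)$ or $\tau_X(v,w)\le R<\tau_X(u,w)$. We count the two cases separately. Set aside every edge that has a violation.
2. Greedily set aside further edges until each remaining subpath has delay at most $\rho_{r+1}/2$. This needs at most $2D/\rho_{r+1}$ edges. Call the remaining subpaths *segments*.
3. Replace each segment that has a bridge by two shortcuts through that bridge. These exist because $R+\rho_r/2\le3\rho_r$, and their total delay is at most $6\rho_r$.
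4. Split every other segment into maximal subpaths of constant label, setting aside the edges between them. These subpaths are the pieces of level $r+1$.

Each piece of level $L$ is replaced by one shortcut. The edges set aside are kept in the new path.

We use the following counts at level $r$:

- $a_r$ is the number of pieces;
- $g_r$ is the number of segments, with $g_{-1}=1$;
- $x_r$ is the number of violations plus the number of edges set aside in step 2;
- $s_r$ is the sum of $|\operatorname{Near}_r(Q)|$ over all pieces $Q$.

Whp, the conclusion of Lemma A.1 holds simultaneously for all eligible subpaths of $P$, since there are at most $N^2$ of them. If it fails, or if (3) fails, we set all counts of later levels to zero. This permits the use of both statements in the expectations below.

For an edge $e\colon u\to v$ of a piece, $\tau_X(w,v)\le\tau_X(w,u)+\tau(e)$. So a given pivot causes a violation of the first kind with probability at most $\tau(e)/\rho_r$, and only if it belongs to $\operatorname{Near}_r(u)$. The second kind is symmetric. By (3),
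$$\mathbb E x_r\le\frac{2p_rz_rD}{\rho_r}+\frac{2D}{\rho_{r+1}}=O(k^r\log n). \tag{4}$$
Clearly $g_r\le a_r+x_r$.

Along a segment, the first set of the label can only grow, and the second can only shrink. Therefore the new pieces of one segment have distinct labels and lie in distinct parts. Their neighborhoods are disjoint, so Lemma A.1 gives
$$s_r\le z_rg_{r-1}. \tag{5}$$
This also holds for $r=0$.

Along a piece $Q$, a pivot enters the first set at most once more often than it leaves it. It leaves the second set at most once more often than it enters it. Leaving the first set and entering the second set are violations. Only pivots in $\operatorname{Near}_r(Q)$ occur in these labels.

The expected number of label changes inside segments is thus at most $\mathbb E x_r+2p_r\mathbb E s_r$. With (5), we obtain
$$\mathbb E a_{r+1}\le\mathbb E g_r+\mathbb E x_r+2Ak^2\log n\cdot\mathbb E g_{r-1}. \tag{6}$$

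Starting from $a_0=g_{-1}=1$, induction with (4), (6), and $g_r\le a_r+x_r$ gives
$$\mathbb E a_r,\ \mathbb E g_r\le(A'k\log n)^{r+1}$$
for a constant $A'$. The gain comes from (6), where the factor $k^2$ is paid only over two levels.

Consecutive replaced subpaths are joined by one edge of $P$. So the new path has at most $3(a_L+\sum_{r<L}g_r)$ edges, and this number has expectation at most $n^{1-\eta+o(1)}$. Its delay is at most $D+\sum_{r<L}6\rho_rg_r$, whose expectation is at most
$$Dk^3(\log n)^{O(L)}=n^{o(1)}D.$$
By Markov's inequality, each quantity exceeds five times its bound with probability at most $1/5$. Including the exceptional events, the failure probability is less than $1/2$. ∎

### A.4 Paths with few edges (Lemma 4.3)

We maintain a set $H$ satisfying claim 1, and numbers $h$ and $\alpha$. The invariant is that every pair with $d(u,v)\le2N$ has a path with at most $h$ edges and cost at most $\alpha\,d(u,v)$. Initially $H=\emptyset$, $h=N$, and $\alpha=1$.

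Suppose that $h>D$. Let $\kappa=n^{o(1)}$ be an integer to be specified below. For each power of two $\Delta\in[1/(4\kappa),4\alpha N]$, put $\theta=\Delta/h$ and apply Lemma 4.2 independently $O(\log n)$ times to the current graph.

After all these runs, add to $H$ an edge of cost $\lfloor\theta t\rfloor$ for each shortcut of delay $t$ found with unit $\theta$. By (1), the underlying path has an integer cost of at most $\theta t$. So claim 1 is preserved.

For each relevant pair, fix beforehand a path as in the invariant, and let $z$ be its cost. If $z\le\Delta$, its delay is at most $3h$, by (1). Setting aside at most $3h/D$ edges leaves at most $4h/D$ subpaths of delay at most $D$. Whp, every one of these polynomially many subpaths is replaced in some run.

The resulting path has at most
$$(4h/D)\,n^{1-\eta+o(1)}\le h\,n^{-\eta/4}$$
edges. Its delay is at most $3h+4h\,n^{o(1)}$, and we choose $\kappa$ so that this is at most $\kappa h$. Its cost is then at most $\kappa\Delta$.

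If $z\ge1$, choose $\Delta\in[z,2z)$, which gives cost at most $2\kappa z$. If $z=0$, choose $\Delta<1/\kappa$. Then the cost is an integer less than 1, hence zero. The invariant now holds with $\lfloor hn^{-\eta/4}\rfloor$ and $2\kappa\alpha$.

After $O(1/\eta)$ iterations we have $h\le D$ and $\alpha=n^{o(1)}$. Throughout, the number of explicit edges is $m=O(n^{3-\delta})+n^{2+2\eta+o(1)}$. By the choice of $\eta$, we have $n^{2\eta}m=O(n^{3-\varepsilon_0})$. The polylogarithmically many calls of Lemma 4.2 therefore meet the time bound. ∎

### A.5 Estimates that respect every edge (Lemma 4.4)

Add the set $H$ of Lemma 4.3. Choose powers of two $e_0\in[N,2N)$ and $\Lambda\in[n^{1-\eta/4},2n^{1-\eta/4})$. Then $D/\Lambda\le n^{-\eta/5}$.

We maintain a function $\psi$, an integer $C\ge1$, and a power of two $e$, which may be less than 1. With $\theta=e/\Lambda$, the invariant is:

- (a) $\psi(s)=0$ and $d(s,v)\le\psi(v)\le e_0$ for all $v$;
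- (b) $\psi(v)\le\psi(u)+C\,d(u,v)+e$ for all $u,v$;
- (c) all values of $\psi$ are multiples of $\theta$.

Initially $\psi(v)=e_0$ for $v\ne s$, and $C=1$, $e=e_0$.

**One step.** Use delays with unit $\theta/(2C)$. By (1), every path $Q$ with $|Q|$ edges satisfies
$$2C\,c(Q)\le\theta\,\tau(Q)\le4C\,c(Q)+\theta|Q|. \tag{7}$$
Define
$$\psi'(v)=\min\{\psi(u)+\theta\,\tau(Q): Q\text{ is a path from some vertex }u\text{ to }v\},$$
where empty paths are allowed. Then $\psi'\le\psi$, and (7) shows that (a) is preserved.

If $d(u,v)\le e_0$, Lemma 4.3 and (7) give
$$\psi'(v)\le\psi'(u)+4\alpha C\,d(u,v)+\theta D.$$
If $d(u,v)>e_0$, the same inequality follows from (a). So (b) holds with $C'=4\alpha C$ and $e'=\theta D$. Property (c) is preserved because $\theta$ is a multiple of $e'/\Lambda$.

**Computing the step.** Let a path $Q$ from $u$ attain $\psi'(v)$. By (7) and (b),
$$\psi(u)+2C\,c(Q)\le\psi'(v)\le\psi(v)\le\psi(u)+C\,c(Q)+e.$$
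Thus $C\,c(Q)\le e$ and $\psi(u)\le\psi(v)$. For a vertex $w$ on $Q$, applying (b) to $(u,w)$ and to $(w,v)$ gives $|\psi(w)-\psi(v)|\le2e$. So $Q$ lies in one of the sets
$$X_i=\{w: 4ei\le\psi(w)<4e(i+2)\},\qquad i\in\mathbb Z.$$

In each nonempty $X_i$ run one search with horizon $8\Lambda$. Every $w\in X_i$ is a start vertex, with the integer start time $(\psi(w)-4ei)/\theta$. If $v$ is reached at time $t$, then $4ei+\theta t\ge\psi'(v)$, and equality holds in a set containing $Q$.

The sets with even $i$ are disjoint, as are those with odd $i$. Hence two search tasks of load 1 determine $\psi'$. By Lemma 4.1, they take time $O^*(n^{3-\gamma\eta/16})=O^*(n^{3-\varepsilon_0})$.

**Rounding.** After $O(1/\eta)$ steps we have $e<1/N$ and $C=n^{o(1)}$. Consider the $1/e>N$ shifts $\sigma\in\{0,e,\dots,1-e\}$. For each vertex $u$, exactly one of them satisfies
$$\lfloor\psi(u)+\sigma+e\rfloor\ne\lfloor\psi(u)+\sigma\rfloor.$$
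Choose a shift for which this happens at no vertex, and return $\bar\psi=\lfloor\psi+\sigma\rfloor$.

By (a), $\bar\psi(s)=0$ and $\bar\psi(v)\ge d(s,v)$. For an edge $u\to v$ of cost $c$, property (b) gives
$$\bar\psi(v)\le\lfloor\psi(u)+\sigma+e\rfloor+Cc=\bar\psi(u)+Cc.$$
This proves the lemma. ∎

### A.6 Linear context-free rewriting systems (Theorem 6.3)

We decompose each rule into a constant number of simpler rules, one of which carries its cost. The *elementary unary rules* do one of the following: add one terminal at an end of a component, concatenate two components, permute the components, or insert an empty component.

Consider a rule with premises $B$ and $C$. Divide each component of its result that contains a variable into alternating $B$-segments and $C$-segments. Each segment contains at least one variable of its own premise and none of the other. Terminals are assigned to a neighboring segment.

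Elementary unary rules produce the tuple of $B$-segments from $B$, without increasing its arity. The same holds for $C$. One binary rule then concatenates the segments, and further unary rules insert the components that contain no variable. Rules with one premise need only unary steps. Rules without premises start from an axiom for the tuple with no components. No arity exceeds $f$.

An item consists of a nonterminal and a pair of states for each component, so there are $O(n^{2f})$ items. An elementary unary rule has at most $2f+1\le3f-1$ state variables. If it adds a terminal, its instances also carry the corresponding transition cost. We list all these instances explicitly.

Now consider a new binary rule whose three nonterminals have arities $e_A,e_B,e_C$. It has no terminals and no empty components, and adjacent variables come from different premises. Hence each state variable occurs in exactly two of the three items, once in each. There are therefore $e_A+e_B+e_C$ state variables.

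If this number is less than $3f$, we list the instances explicitly. Otherwise all three arities equal $f$, and every two items share exactly $f$ variables. Grouping these variables into three $f$-tuples turns the rule into a product rule of order $n^f$.

We have obtained a $(1/f)$-system of order $n^f$. A derivation of cost $v$ uses at most $v$ original rules. It therefore has $O(v+1)$ leaves and Strahler number $O(\log(v+2))$, so the class is shallow. Finite auxiliary values are sums of $O(1)$ input costs and original values, and thus have $b+O(1)$ bits. Corollary 5.3 gives the time bound $O(n^{f(3-\varepsilon)}b^{O(1)})$, where $\varepsilon>0$ depends only on $f$. ∎
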